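\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\JC}{\mathcal{J}}
\newcommand{\KC}{\mathcal{K}}
\newcommand{\img}{\operatorname{IMG}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Growth of iterated monodromy groups]{Growth of iterated monodromy groups of quadratic polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the growth type of the iterated monodromy group of every postcritically-finite quadratic polynomial. Apart from $z^2$ and $z^2-2$, the growth is exponential if two periodic subtrees of the Hubbard tree touch at a point that is not postcritical, and intermediate otherwise. This proves the conjecture that non-renormalizable quadratic polynomials with dendrite Julia set give groups of intermediate growth, and shows that the airplane group has intermediate growth. We also show that the conjecture fails in every degree $d\geq 3$.
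\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The \emph{iterated monodromy group} $\img(f)$ of a postcritically-finite polynomial $f$ records the monodromy of all iterates of $f$ in a single finitely generated group, see \cite{N1}. It is natural to ask how the growth of this group can be read from the dynamics of $f$.

Both exponential and intermediate growth occur already in degree two. The group of the Basilica $z^2-1$ has exponential growth \cite{GZ}. Nekrashevych proved the same whenever two bounded Fatou components have intersecting closures \cite{N2}, and obtained renormalizable examples with dendrite Julia set by tuning \cite{N3}. On the other hand, Bux and P\'erez showed that $\img(z^2+i)$ has intermediate growth \cite{BP}, and two further quadratic examples were found in \cite{DKRWZ}. These results support a conjecture that goes back to Nekrashevych (see \cite{BP,DKRWZ} and \cite[Section~1]{HM}): \emph{a non-renormalizable postcritically-finite quadratic polynomial with dendrite Julia set has iterated monodromy group of intermediate growth}. The Chebyshev polynomial $z^2-2$, whose group is infinite dihedral, is an obvious exception.

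Hlushchanka and Meyer showed that the analogous statement is false in degree $8$ \cite[Theorem~1.4]{HM}. They left open the quadratic case, as well as the growth of the group of the \emph{airplane}, the real quadratic polynomial whose critical point has period $3$. Here we settle the growth type for all postcritically-finite quadratic polynomials.

\begin{definition}\label{def:contact}
Let $H$ be the Hubbard tree of $f$ and $P$ its finite postcritical set. A point $a\in H\setminus P$ is a \emph{contact point} if there are $n\geq1$ and subtrees $K,K'\subset H$, each meeting $P$, such that
\[
f^n(K)\subset K,\qquad f^n(K')\subset K',\qquad K\cap K'=\{a\}.
\]
\end{definition}

One should think of a point outside $P$ where two small Julia sets of a renormalization touch.

\begin{theorem}\label{thm:main}
Let $f(z)=z^2+c$ be postcritically-finite, $c\neq0,-2$. If the Hubbard tree of $f$ has a contact point, then $\img(f)$ contains a free semigroup of rank $2$. Otherwise $\img(f)$ has intermediate growth.
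\end{theorem}

The two excluded groups have linear growth. The conjecture is a special case of the theorem.

\begin{cor}\label{cor:conj}
Let $f(z)=z^2+c$, $c\neq-2$, be postcritically-finite and not renormalizable, with dendrite Julia set. Then $\img(f)$ has intermediate growth.
\end{cor}

\begin{cor}\label{cor:airplane}
The group of the airplane has intermediate growth. So does $\img(z^2+c)$ whenever $c\neq 0,-2$ and the critical orbit lands on a fixed point.
\end{cor}

The second statement includes $c=-1.5436\dots$, which is renormalizable with touching small Julia sets. Thus the condition $a\notin P$ in Definition~\ref{def:contact} cannot be dropped.

We also find the exact range of degrees in which \cite[Theorem~1.4]{HM} holds.

\begin{theorem}\label{thm:degrees}
Let $d\geq2$. A postcritically-finite polynomial $f$ of degree $d$ with the following properties exists if and only if $d\geq3$.
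\begin{enumerate}[label=(\arabic*),font=\normalfont]
\item Its Julia set is a dendrite.
\item All its finite postcritical points are leaves of this dendrite.
\item It is not renormalizable.
\item $\img(f)$ has exponential growth.
\end{enumerate}
\end{theorem}

We do not obtain a classification in degree $d\geq3$ or for non-polynomial maps, and our upper bound on growth is not quantitative.

The main work is the upper bound. We represent group elements by walks in the Hubbard tree. Exponential growth would give a stationary random walk of positive entropy whose lifts never backtrack. We show that the group element spelled by a segment of such a walk is determined by the steps outside the segment and a few integers. This forces the entropy to vanish. The reduction to words that lose no length under lifting is in the spirit of \cite{BP} and of Francoeur's incompressible elements \cite{Fr}. Counting traversals and exploiting U-turns is an idea of Bartholdi, Nekrashevych, and Zheng \cite{BNZ}, who used it for groups with linear Schreier graphs. The lower bound relies on the tree-like structure of Schreier graphs found by Nekrashevych \cite{N1}. The examples in Theorem~\ref{thm:degrees} use, as in \cite{HM}, an element of infinite order together with a generator at a fixed point.

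Section~\ref{sec:background} contains background, and Section~\ref{sec:exp} proves the lower bound. Section~\ref{sec:reduction} reduces the upper bound to Proposition~\ref{prop:key}, which is proved in Sections~\ref{sec:walks}--\ref{sec:entropy}. Corollary~\ref{cor:conj} is deduced in Section~\ref{sec:renorm}, and Theorem~\ref{thm:degrees} in Section~\ref{sec:degrees}.

\subsection{Notation}
Let $X=\{0,1\}$, and let $X^*$ be the set of finite words over $X$. Groups act on the right. The \emph{section} $g|_x$ of an automorphism $g$ of $X^*$ is defined by $(xy)^g=x^gy^{g|_x}$. The arc between two points of a tree is $[x,y]$. Shannon entropy is denoted by $\Ent$.

\section{Background}\label{sec:background}

\subsection{Renormalization}
We use the definition from \cite[Section~10]{HM}. A polynomial $f$ of degree $d$ is \emph{renormalizable} if there are $n\geq1$ and Jordan domains $U,V$ with $\overline U\subset V$ such that $f^n\colon U\to V$ is proper, has degree at least $2$ and less than $d^n$, and has connected filled Julia set. We use freely that a postcritically-finite polynomial expands the orbifold metric near its Julia set \cite[\S19]{Mi}.

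\subsection{Kneading trees}
For inductive arguments we need an abstract version of Hubbard trees.

\begin{definition}
A \emph{kneading tree} is a finite tree $H$, not a point, with subtrees $H_0,H_1$ such that $H=H_0\cup H_1$ and $H_0\cap H_1=\{o\}$, and with a continuous map $f\colon H\to H$ that is injective on each $H_\eps$. We require the following.
\begin{enumerate}[label=(K\arabic*)]
\item The orbit $P$ of $c=f(o)$ is finite, and $H$ is its convex hull.
\item If $x\neq y$ have finite orbits, then $o\in f^n([x,y])$ for some $n\geq0$.
\end{enumerate}
\end{definition}

The Hubbard tree of a postcritically-finite $z^2+c$, $c\neq0$, is a kneading tree with $o=0$, see \cite{DH}. For (K2), note that $[x,y]$ either contains the center of a Fatou component or lies in the Julia set, where $f$ expands. Definition~\ref{def:contact} makes sense for all kneading trees.

We have $f(H)=H$, since $f(H)$ is connected and contains $P$. Moreover, \emph{$c$ is an endpoint of $H$}. Indeed, some point of $P$ is an endpoint, and every preimage of an endpoint is either an endpoint or $o$.

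The group $G(H)$ is generated by automorphisms $\gamma_p$ of $X^*$, $p\in P$, defined as follows. The generator $\gamma_c$ changes the first letter of a word, and the others do not. If $q\in P\cap H_\eps$, then
\[
\gamma_{f(q)}|_\eps=\gamma_q ,
\]
where for $q=o$ we use only $\eps=1$. All other first-level sections of generators are trivial. Thus each generator occurs exactly once as such a section. If $o\notin P$, all generators are involutions.

\begin{theorem}[Bartholdi--Nekrashevych \cite{BN}]\label{thm:BN}
Let $H$ be the Hubbard tree of a postcritically-finite $f(z)=z^2+c$, $c\neq0$. Then $\img(f)\cong G(H)$. This group is weakly branch if $c\neq-2$.
\end{theorem}

This is \cite[Theorem~5.1 and Sections~3--4]{BN}. There the recursion is written in terms of the kneading sequence, which is the itinerary of $c$ with respect to $H_0,H_1$. By (K2), distinct points of $P$ have distinct itineraries, so the generators correspond to ours. A weakly branch group satisfies no law \cite{Ab}, so it does not have polynomial growth by Gromov's theorem \cite{Gr}.

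\section{A criterion for exponential growth}\label{sec:exp}

Let $H$ be a kneading tree. For a subtree $L$, an \emph{$L$-product} is a product of the generators $\gamma_p$, $p\in L\cap P$, each taken once, in any order.

\begin{lemma}\label{lem:product}
Let $\tau$ be an $L$-product, and let $L'$ be a component of $f^{-1}(L)$ that meets $H_\eps$. If $c\notin L$, then $\tau$ fixes $\eps$ and $\tau|_\eps$ is an $L'$-product. If $c\in L$, then $\tau$ moves $\eps$ and $\tau^2|_\eps$ is an $L'$-product. In particular, an $H$-product is transitive on each $X^j$.
\end{lemma}

\begin{proof}
In the first case $L'=f^{-1}(L)\cap H_\eps$, and in the second $L'=f^{-1}(L)$. Now apply the definition of the generators.
\end{proof}

\begin{prop}\label{prop:exp}
If $H$ has a contact point, then $G(H)$ contains a free semigroup of rank $2$.
\end{prop}

\begin{proof}
Take $a,n,K,K'$ as in Definition~\ref{def:contact}, a $K$-product $\tau$, and a $K'$-product $\tau'$. These involve disjoint sets of generators.

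The point $a$ is periodic. Let $a=a_0,a_1,\dots$ be its periodic backward orbit, let $a_i\in H_{\eps_i}$, and put $\xi_j=\eps_1\dots\eps_j$. Let $L_0=K$, and let $L_i$ be the component of $f^{-1}(L_{i-1})$ containing $a_i$. By Lemma~\ref{lem:product}, the $\tau$-cycle of $\xi_j$ has length $2^{\#\{i<j\,:\,c\in L_i\}}$. We have $L_i\supset f^{kn-i}(K)$ whenever $kn\geq i$, and some iterate of $K$ contains $c$ by (K2). So this length tends to infinity. The same holds for $\tau'$.

Consider the bipartite graph that joins each point of $X^j$ to its cycle under each generator. It is connected by Lemma~\ref{lem:product}. Let $D_j$ be the sum, over $p\in P$, of $2^j$ minus the number of cycles of $\gamma_p$ on $X^j$. The recursion gives $D_j=2^{j-1}+D_{j-1}$, so $D_j=2^j-1$. Hence this graph has one more vertex than edges, and it is a tree.

Now form the graph whose vertices are the cycles of $\tau$ and the cycles of $\tau'$ on $X^j$, and whose edges are the points of $X^j$. It is a forest: since $\tau$ and $\tau'$ share no generator, a circuit in it would give a closed path without backtracking in the above tree. Let $O$ be the $\tau$-cycle of $\xi_j$. The branches of the forest at $O$ are indexed by the points $y\in O$. Both $\tau$ and $\tau'$ keep each point in its branch, except that $\tau$ sends $y\in O$ to $y^\tau$. So a positive word that begins with $\tau$ and has length less than $\#O$ sends $\xi_j$ to an edge on the $O$-side of the edge $\xi_j$. Likewise, a short positive word beginning with $\tau'$ sends $\xi_j$ to the other side. Letting $j\to\infty$, we see that nonempty positive words are nontrivial, and that positive words with different first letters are different.
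\end{proof}

\section{Reduction to a mixing tree}\label{sec:reduction}

Let $H$ be a kneading tree. Choose a fixed point $\alpha$ of $f$, in $P$ if possible. Note that $\alpha\neq o$. As vertices of $H$ we take $o$, $\alpha$, the points of $P$, and the branch points. Then $f$ maps vertices to vertices, and each edge homeomorphically onto a union of edges. By (K2), every edge has an iterate containing the edge at $c$.

\begin{lemma}\label{lem:star}
There are $m\geq1$ and subtrees $K_i\ni\alpha$, $i\in\Z/m$, that cover $H$, pairwise meet only in $\alpha$, and satisfy $f(K_i)=K_{i+1}$ and $o\in K_0$. Each $K_i$ is an iterated image of an edge. If $\alpha\in P$, then $f^n(e)=K_{i+n}$ for every edge $e\subset K_i$ and all large $n$.
\end{lemma}

\begin{proof}
The map $f$ permutes the germs of edges at $\alpha$, with order $q$, say. For an edge $e$ at $\alpha$, the trees $f^{qn}(e)$ increase and stabilize at a tree $L(e)$. The map $f$ permutes the trees $L(e)$ and preserves inclusions. Take one that is minimal under inclusion, and let the $K_i$ be its distinct images. All of them are minimal. If $K_i$ contains an edge $e$ at $\alpha$, then $L(e)\subset K_i$, so $L(e)=K_i$. Hence distinct $K_i$ meet only in $\alpha$. Their union is an invariant subtree containing $c$, so it is $H$. If $\alpha\in P$, every edge has an iterate containing an edge at $\alpha$, which gives the last claim.
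\end{proof}

If $m\geq2$ and $\alpha\notin P$, then $\alpha$ is a contact point. In all other cases we construct an object of the following kind.

\begin{definition}
A \emph{mixing model} of $H$ consists of a finite tree $T=T_0\cup T_1$, where the subtrees $T_\eps$ meet in a single vertex $\bar o$; a continuous map $\varphi\colon T\to T$ that preserves vertices and is injective on each $T_\eps$; a vertex $\bar p$ for each $p\in P$, called the \emph{location} of $\gamma_p$; and a partition of the edges into \emph{classes} indexed by $\Z/m$. We require the following.
\begin{enumerate}[label=(M\arabic*)]
\item There are exactly two edges $e^0\subset T_0$, $e^1\subset T_1$ at $\bar o$, both of class $0$. We have $\varphi(\bar o)=\bar c$, and there is exactly one edge $e_c$ at $\bar c$.
\item If $e$ has class $i$, then $\varphi(e)$ consists of edges of class $i+1$, and $\varphi^n(e)$ is the union of all edges of class $i+n$ for all large $n$.
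\item If $q\in P\cap H_\eps$, then $\bar q\in T_\eps$ and $\varphi(\bar q)=\overline{f(q)}$.
\item If $m\geq2$, then $P$ contains a fixed point $\alpha$.
\end{enumerate}
\end{definition}

If $\alpha\in P$, take $T=H$, with the edges of $K_i$ as class $i$.

If $\alpha\notin P$ and $m=1$, call an edge \emph{outer} if some iterate maps it onto $H$, and \emph{inner} otherwise. Outer edges exist by Lemma~\ref{lem:star}. The image of an inner edge consists of inner edges, and the image of an outer edge contains an outer edge. Let $T$ be obtained by collapsing all inner edges. Let $\varphi$ map each outer edge $e$ homeomorphically onto the projection of $f(e)$, and use a single class.

In both cases only (M1) needs comment. The argument of Section~\ref{sec:background} shows that $\bar c$ is an endpoint, so it suffices to see that $\varphi$ is not injective. An injective $\varphi$ would permute the edges, and would permute the vertices $\bar p$ cyclically. This is impossible if $\alpha\in P$. Otherwise (M2) would force $T$ to be a single edge whose ends are interchanged, although $\alpha$ gives a fixed vertex.

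\begin{prop}\label{prop:key}
Let $T$ be a mixing model of $H$. Suppose that for each $i$ and each component of the complement of the open edges of class $i$, the generators located in that component generate a group of subexponential growth. Then $G(H)$ has subexponential growth.
\end{prop}

We postpone the proof and first derive Theorem~\ref{thm:main}.

\begin{prop}\label{prop:fixed}
If $P$ contains a fixed point, then $G(H)$ has subexponential growth.
\end{prop}

\begin{proof}
We use induction on $\#P$ and apply Proposition~\ref{prop:key} with $T=H$. A component that is a single vertex gives a cyclic group. So we may assume $m\geq2$, and must treat the group $G_i$ generated by the $\gamma_p$ with $p\in\bigcup_{l\neq i}K_l$. We use the indices $1,\dots,m$, so that $c\in K_1$ and $o\in K_m$. For $l<m$, the tree $K_l$ lies in the half $H_\eps$ that contains $\alpha$, and $f$ maps $K_l\cap P$ bijectively onto $K_{l+1}\cap P$.

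Let $H'=K_2\cup\dots\cup K_m$, with the map that equals $f^2$ on $K_m$ and $f$ elsewhere. This is a kneading tree with the smaller postcritical set $P\cap H'\ni\alpha$. It suffices to show that $G_i$ is a quotient of $G(H')$.

For a word $w$ in the generators of $G_i$, let $w'$ be the word in the generators of $G(H')$ obtained by replacing $\gamma_p$ with $\gamma_{f(p)}$ for all $p\in K_1\cup\dots\cup K_{i-1}$. We show by induction on $j$, for all $i$ at once, that $w$ acts trivially on $X^j$ if $w'=1$ in $G(H')$.

If $i\geq2$, then $w$ and $w'$ act in the same way on $X$, the sections $w|_\eps$ are words in the generators of $G_{i-1}$, and $(w|_\eps)'=w'|_\eps$. If $i=1$, then $w$ fixes $X$. Its section on the side of $\alpha$ is a word $u$ in the generators of $G_m$ with $u'=w'$. Its other section is a power of an involution, and the exponent is the exponent sum of $\gamma_\alpha$ in $w'$. This number is even, since its parity is the sign of the action of $w'$ on any sufficiently deep level. In both cases the inductive step follows.
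\end{proof}

\begin{prop}\label{prop:subexp}
If $H$ has no contact point, then $G(H)$ has subexponential growth.
\end{prop}

\begin{proof}
Again we use induction on $\#P$. By Proposition~\ref{prop:fixed} we may assume $\alpha\notin P$, so $m=1$. We must show that the generators located at one vertex of $T$ generate a group of subexponential growth. This is clear unless some collapsed subtree contains two points of $P$.

In that case the edge at $c$ is inner, and some iterate of it contains $o$. So the collapsed subtrees meeting $P$ form a cycle $L_1\ni c,\ L_2,\dots,L_n\ni o$, with $n\geq2$. For $l<n$ the map $f$ is injective on $L_l$ and maps $L_l\cap P$ bijectively onto $L_{l+1}\cap P$. Let $H'$ be the convex hull of $L_n\cap P$. It contains $o$, for otherwise it would be $f^n$-invariant and violate (K2). Hence $H'$ with the map $f^n$ is a kneading tree. It has fewer postcritical points than $H$, and it has no contact point. So $G(H')$ has subexponential growth.

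For a word $w$ in the generators located in $L_l$, define $w'$ by replacing each $\gamma_p$ with $\gamma_{f^{n-l}(p)}$. If $l\geq2$, then $w$ fixes $X$, one of its sections is empty, and the other is a word $u$ with $u'=w'$. If $l=1$, then $w$ and $w'$ act in the same way on $X$, and $(w|_\eps)'=w'|_\eps$. As before, $w'=1$ implies $w=1$. So the group in question is a quotient of $G(H')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Combine Theorem~\ref{thm:BN} and the remark after it with Propositions~\ref{prop:exp} and~\ref{prop:subexp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:airplane}]
The second claim follows from Proposition~\ref{prop:fixed}. The Hubbard tree of the airplane is an interval with vertices $c<\alpha<0<f(c)$. Its edges $[c,\alpha]$, $[\alpha,0]$, $[0,f(c)]$ are mapped onto $[\alpha,f(c)]$, $[c,\alpha]$, $[c,0]$. All of them are outer, so Proposition~\ref{prop:key} applies with cyclic groups at the vertices. Polynomial growth is excluded by Theorem~\ref{thm:BN}.
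\end{proof}

\section{Walks and a self-similar measure}\label{sec:walks}

In Sections~\ref{sec:walks}--\ref{sec:entropy} we fix a mixing model as in Proposition~\ref{prop:key}. We assume, for a contradiction, that $G=G(H)$ has exponential growth.

\subsection{Walks and their sections}
A \emph{cell} of $T$ is a vertex or an open edge. A \emph{step} is either a \emph{move} $v\to e$ or $e\to v$ between an incident vertex and edge, or a \emph{letter} $\gamma_p^{\pm1}$, which starts and ends at $\bar p$. Let $S$ be the finite set of steps. A \emph{walk} is a sequence of steps, each starting where the previous one ends. We picture it as a path that runs between vertices and midpoints of edges and pauses at letters. The \emph{value} $[u]\in G$ of a finite walk $u$ is the product of its letters. Two consecutive moves $v\to e\to v'$ form a \emph{traversal} of $e$ if $v\neq v'$, and a \emph{U-turn} otherwise. Let $t_e(u)$ be the number of traversals of $e$ in $u$.

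Let $r_\eps\colon T\to T_\eps$ be the nearest-point retraction onto $\varphi(T_\eps)$, followed by the inverse of $\varphi|T_\eps$. For $x=\eps_1\dots\eps_j$ put $r_x=r_{\eps_j}\circ\dots\circ r_{\eps_1}$. This map sends each cell $a$ into a single cell $a_x$. It sends an open edge either to a point, or homeomorphically onto one of the arcs into which the $\varphi^j$-preimages of the vertices cut $T$.

The \emph{section} at $x$ of a move $a\to b$ is the move $a_x\to b_x$ if $a_x\neq b_x$, and is empty otherwise. Moves act trivially on $X^*$. Sections of letters are given by the recursion, and sections of walks by
\[
(s_1s_2\dots)_x=s_1|_x\;s_2|_{x^{s_1}}\dots .
\]
By (M3) and the equality $r_0(\bar c)=r_1(\bar c)=\bar o$, a section of a walk is a walk, and $[u_x]=[u]|_x$. Geometrically, $u_x$ is traced by the image of the path $u$ under $r_y$, where $y$ is the current image of $x$ under the letters read so far.

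Each step is a first-level section of exactly one pair $(s,\eps)\in S\times X$. Hence the number of occurrences of a given step in all level $j$ sections of $u$ equals the number of occurrences of one particular step in $u$. In particular,
\begin{equation}\label{eq:total}
\sum_{x\in X^j}|u_x|\leq \#S\cdot|u| .
\end{equation}

We say that $e$ \emph{covers} $e'$ if $e'\subset\varphi(e)$, and then denote by $I(e,e')$ the subarc of $e$ mapped onto $e'$. By (M2) the covering relation is strongly connected. Each traversal of $e'$ makes exactly one of the two first-level sections cross $I(e,e')$, and each traversal of $e$ by a section includes such a crossing. Therefore, if $u$ has no U-turns,
\begin{equation}\label{eq:mono}
t_e(u_0)+t_e(u_1)\leq t_{e'}(u).
\end{equation}
A bi-infinite walk is \emph{monotone} if it has no U-turns, and its two sections cross each arc $I(e,e')$ once during each of their traversals of $e$ and at no other time.

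\subsection{Entropy}
Let $\nu$ be a finite shift-invariant measure on bi-infinite walks, of mass $\|\nu\|$. Let $h_n(\nu)$ be $\|\nu\|$ times the entropy of the value $[w_{[0,n)}]$, where $w$ has law $\nu/\|\nu\|$. This sequence is subadditive, and we put
\[
h(\nu)=\inf_n h_n(\nu)/n=\lim_n h_n(\nu)/n .
\]
The function $h$ is upper semicontinuous. It is additive in $\nu$, since the entropy of a mixture of two laws exceeds the mean of their entropies by an amount in $[0,\log2]$.

\begin{lemma}\label{lem:coding}
Let $W_n$ be random finite walks, or pairs of walks, of length $O(n)$. Suppose that for each finite walk $u$ the expected number of occurrences of $u$ in $W_n$ is $n\,\nu(u)+o(n)$, where $\nu(u)$ is the measure of the cylinder $u$. Then $\Ent[W_n]\leq n\,h(\nu)+o(n)$.
\end{lemma}

\begin{proof}
Fix $L$. Cut $W_n$ into blocks of length $L$, and encode their values using a fully supported law close to the law of $[w_{[0,L)}]$ under $\nu/\|\nu\|$. Averaged over the $L$ possible offsets, the expected code length is at most $n(h_L(\nu)/L+\eta)+o(n)$, with $\eta$ as small as we like. The lengths and the leftover steps cost $O(\log n)$.
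\end{proof}

\begin{prop}\label{prop:measure}
There are a shift-invariant probability measure $\nu$ with $h(\nu)>0$ and a shift-invariant Borel set $\Omega$ of full measure with the following properties.
\begin{enumerate}[label=(\alph*),font=\normalfont]
\item Each $w\in\Omega$ is monotone and traverses every edge infinitely often in the past and in the future. Both its sections belong to $\Omega$.
\item Let $A$ be a Borel set of walks, and $j,n\geq 1$. Among the steps made by the level $j$ sections of $w$ during $[0,n)$, count those at which the section, with its time origin at that step, lies in $A$. The expectation of this number is $n\,\nu(A)$.
\item There is a constant $C$ such that $|t_e(u)-t_{e'}(u)|\leq C$ for all edges $e,e'$ of the same class and all finite segments $u$ of walks in $\Omega$.
\end{enumerate}
\end{prop}

\begin{proof}
Represent a uniformly random element of the ball of radius $n$ in $G$ by a walk of length $O(n)$. Along a subsequence, the expected frequencies of subwalks converge to an invariant measure $\nu_0$. By Lemma~\ref{lem:coding}, $h(\nu_0)>0$.

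For an invariant measure $\mu$, define $\Lambda\mu$ as follows. Take the two sections of $w$ and delete all their U-turns. Let $\Lambda\mu(A)$ be the $\mu$-integral of the number of remaining steps made at time $0$ at which the recentered walk lies in $A$. By Poincar\'e recurrence, a section with a remaining step is almost surely bi-infinite. For a cylinder $u$, the number $\Lambda\mu(u)$ is the frequency of $u$ in the two reduced sections, and it can be computed from $w_{[0,n)}$ up to an error $O(\|\mu\|/n)$. So $\Lambda$ is linear and weak-$*$ continuous.

The value of a walk is determined by the values of its two sections and one bit. Hence $h(\Lambda\mu)\geq h(\mu)$ by Lemma~\ref{lem:coding}. The masses $\|\Lambda^j\nu_0\|$ are bounded by \eqref{eq:total}. A limit point $\nu$ of the Ces\`aro averages of $\Lambda^j\nu_0$ therefore satisfies $\Lambda\nu=\nu$ and $h(\nu)\geq h(\nu_0)>0$. Almost no walk has a U-turn.

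Write $t_e(\nu)$ for the frequency of traversals of $e$. By \eqref{eq:mono}, $t_e(\nu)\leq t_{e'}(\nu)$ whenever $e$ covers $e'$. By strong connectivity all these frequencies are equal. So crossings of $I(e,e')$ other than one per traversal of $e$ have frequency zero, and almost every walk is monotone. In particular nothing is deleted from its sections. Since $\Lambda\nu=\nu$, all nonempty iterated sections of almost every walk are monotone too.

For a segment $u$ of a monotone walk, the two sides of \eqref{eq:mono} differ by at most $4$, because only incomplete traversals at the ends are lost. By (M2), two edges of the same class lie in $\varphi^n(e)$ for a common $e$ and $n$. Iterating the estimate $n$ times gives (c).

Let $F$ be the set of walks that traverse every edge, and let $\nu_F$ be the restriction of $\nu$ to $F$. If a section of $w$ lies in $F$, then so does $w$. Hence $\nu_F\leq\Lambda\nu_F$, and
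\[
t_e(\nu_F)\leq t_e(\Lambda\nu_F)=t_{e'}(\nu_F)\qquad\text{if $e$ covers $e'$.}
\]
Again equality holds throughout. So, for almost every $w\in F$, a section of $w$ that traverses some edge lies in $F$. Both sections do traverse an edge, because $w$ traverses $e_c$. Thus $\Lambda\nu_F=\nu_F$.

By (c) and recurrence, almost every walk outside $F$ avoids an entire class of edges. The hypothesis of Proposition~\ref{prop:key} gives $h(\nu-\nu_F)=0$. Replace $\nu$ by $\nu_F/\|\nu_F\|$. Then (b) is the identity $\Lambda^j\nu=\nu$, and (a) holds after discarding countably many null sets.
\end{proof}

\section{States and loops}\label{sec:states}

The goal of this section is the following rigidity statement.

\begin{prop}\label{prop:rigid}
After discarding a null set from $\Omega$, the following holds. If $w,w'\in\Omega$ agree outside $[0,k)$, and each step occurs equally often in $w_{[0,k)}$ and in $w'_{[0,k)}$, then $[w_{[0,k)}]=[w'_{[0,k)}]$.
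\end{prop}

\subsection{The graph of states}
A \emph{state} $\sigma$ over a cell $a$ assigns an orientation $\sigma(x)$ to $a_x$ for every $x\in X^*$ such that $a_x$ is an edge. We require \emph{coherence}: if $a_x$ is an edge on which $r_\eps$ is not constant, then $r_\eps$ carries $\sigma(x)$ to $\sigma(x\eps)$. The section $\sigma_x$ is the state $y\mapsto\sigma(xy)$ over $a_x$.

Let $s$ be a step from $a$ to $b$, and let $\sigma,\sigma'$ be states over $a,b$. We draw an \emph{arrow} $\sigma\to\sigma'$ labeled $s$ if the following hold for every $x$.
\begin{itemize}
\item If $s|_x$ is empty and $a_x$ is an edge, then $\sigma'(x^s)=\sigma(x)$.
\item If $s|_x$ is a move $e\to v$, then $\sigma(x)$ points towards $v$.
\item If $s|_x$ is a move $v\to e$, then $\sigma'(x)$ points away from $v$.
\end{itemize}
This defines a directed graph $Y$, with three immediate properties. First, an arrow labeled $s$ gives an arrow $\sigma_x\to\sigma'_{x^s}$ labeled $s|_x$, or an equality of these states if $s|_x$ is empty. Second, an arrow labeled by a letter has a reverse arrow labeled by the inverse letter. Third, a state over an edge has at most one incoming and at most one outgoing arrow, since the states at the ends of these arrows are restrictions of it.

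At each time, a walk $w\in\Omega$ has a state: orient each edge $a_x$ in the direction in which the section currently at $x$ is traversing it. Coherence follows from monotonicity, and $w$ becomes a directed path in $Y$. Since all sections are bi-infinite, \emph{this state is determined by the past of $w$ alone, and also by its future alone}.

\subsection{Loops}
A \emph{loop} $\beta$ is a closed path in $Y$ that may use arrows in either direction. Its value $[\beta]$ is the product of its letters, inverted on arrows used backwards. Concatenating the sections of $\beta$ along a cycle of $[\beta]$ on $X^j$ gives a loop, called a \emph{level $j$ lift} of $\beta$. A \emph{lift} means a level $1$ lift.

A stay of $\beta$ at a state over an edge is a \emph{positive passage} if $\beta$ follows the two arrows, a \emph{negative passage} if it runs against them, and a backtrack otherwise. Let $\delta_e(\beta)$ be half the signed number of passages over $e$. It is an integer, because a closed path in $T$ crosses $e$ equally often in both directions.

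Suppose that $e$ covers $e'$. A passage of $\beta$ over $e'$ makes exactly one lift cross $I(e,e')$. By coherence, the crossing agrees with the orientation of $e$ in the current state of that lift exactly when the passage is positive. During one stay of a lift at a state over $e$, the net number of crossings of $I(e,e')$ along this orientation is $1$ for a positive passage, $-1$ for a negative one, and $0$ otherwise. Hence $\delta_{e'}(\beta)$ is the sum of $\delta_e$ over the lifts of $\beta$. Iterating this and using (M2), we see that $\delta_e$ depends only on the class of $e$. We obtain a vector $\delta(\beta)=(\delta_i(\beta))_{i\in\Z/m}$ with
\begin{equation}\label{eq:sum}
\delta_{i+1}(\beta)=\sum_{\text{lifts }\beta'}\delta_i(\beta').
\end{equation}
A passage over $e_c$ makes \emph{each} section cross one of $I(e^0,e_c)$ and $I(e^1,e_c)$. The same count therefore gives
\begin{equation}\label{eq:half}
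\delta_0(\beta')=\tfrac12\delta_1(\beta)\quad\text{for both lifts $\beta'$, if $[\beta]$ fixes $X$.}
\end{equation}

Let $Z$ be the set of base states of loops $\beta$ such that $\delta(\beta)\neq0$ and $[\beta]$ is transitive on every level. \emph{The set $Z$ is countable.} Indeed, let $\sigma$ be the base state of such a loop. The unique level $j$ lift visits each $\sigma_x$, $x\in X^j$, and is not constant by \eqref{eq:sum}. If $\sigma_x$ lies over an edge, the move by which the lift leaves it reveals the orientation $\sigma(x)$. So $\sigma$ is determined by the finite sequence of labels and directions of the arrows of $\beta$.

By Poincar\'e recurrence we may shrink $\Omega$, keeping Proposition~\ref{prop:measure}, so that each $w\in\Omega$ returns infinitely often in the future to every state of $Z$ that it visits. Call a component of $Y$ \emph{regular} if it contains a state of a walk in $\Omega$, and call a loop regular if its component is. Lifts of regular loops are regular.

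\begin{lemma}\label{lem:parity}
Let $\beta$ be a regular loop. Then $[\beta]$ moves the points of $X$ if and only if $\delta_1(\beta)$ is odd. Moreover, all $\delta_i(\beta)$ have the same parity.
\end{lemma}

\begin{proof}
Take an edge $e$. By (M1) and (M2), some iterate of $\varphi$ is not injective on $e$. Let $k$ be maximal such that $\varphi^k|e$ is injective. Then the arc $\varphi^k(e)$ contains $e^0$ and $e^1$, and there is $x\in X^k$ such that $r_x$ maps this arc homeomorphically onto $e$. For each prefix $x'$ of $x$, the point $r_{x'}(\bar o)$ is an interior point of an arc, so it is not $\bar c$. Hence the letters located at $\bar o$ fix $x$. It follows that $\gamma_c^{\pm1}$ interchanges $0x$ and $1x$, while all other letters located at $\bar c$ fix both words.

A state $\sigma$ over $\bar c$ assigns orientations $\sigma(0x)$ and $\sigma(1x)$ to $e$. Let $d_\eps$ be the orientation of $e$ that corresponds under $r_x$ to passing through $\bar o$ from $T_\eps$ to $T_{1-\eps}$. Thus $d_0\neq d_1$. By coherence, $(\sigma(0x),\sigma(1x))=(d_0,d_1)$ if $\sigma$ is the head of an arrow labeled $e_c\to\bar c$. The pair is $(d_1,d_0)$ if $\sigma$ is the tail of an arrow labeled $\bar c\to e_c$.

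After conjugating $\beta$, we may assume that it does not lie entirely over $\bar c$. A maximal stay of $\beta$ over $\bar c$ then contains an odd number of letters $\gamma_c^{\pm1}$ exactly when it joins arrows of the two different kinds. So the number of these letters in $\beta$ has the parity of the number of uses of arrows labeled $e_c\to\bar c$. This is the parity of $\delta_{e_c}(\beta)=\delta_1(\beta)$, which proves the first claim.

For the second, let $m\geq2$. By (M4), $f^j(c)=\alpha$ for all large $j$. The number of letters $\gamma_\alpha^{\pm1}$ in $\beta$ then equals the number of letters $\gamma_c^{\pm1}$ in its level $j$ lifts. By the first claim and \eqref{eq:sum}, this number is congruent to $\delta_{1+j}(\beta)$ modulo $2$. Now vary $j$.
\end{proof}

Accordingly, we call a regular loop \emph{odd} or \emph{even}. An odd loop $\beta$ has a single lift, which is again odd. So it has a single lift $\beta_j$ at each level $j$, and $\delta(\beta_j)$ is a cyclic shift of $\delta(\beta)$. We will use the following observation twice.

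\begin{enumerate}[label=($*$)]
\item \emph{A regular loop that has exactly one lift with $\delta\neq0$ at each level is odd.}
\end{enumerate}
Indeed, by \eqref{eq:sum} the vectors $\delta$ of these lifts are the successive cyclic shifts of one vector, and one of them has $\delta_1\neq0$. If it were even, \eqref{eq:half} would give two nonzero lifts at the next level.

\begin{lemma}\label{lem:sign}
If $\beta$ is a regular loop, then the numbers $\delta_i(\beta)$ are all zero, all positive, or all negative.
\end{lemma}

\begin{proof}
Suppose first that $\beta$ is odd. Let $Y_j$ be the component containing $\beta_j$. It contains the level $j$ sections of all states of $Y_0$. Conjugating $\beta$ shows that $Y_0\subset Z$. So a walk of $\Omega$ in $Y_0$ is recurrent, and $Y_0$ contains a \emph{directed} loop with $\delta\neq0$.

Among all directed loops with $\delta\neq0$ in $\bigcup_jY_j$, choose one, $\kappa$, that minimizes $|\delta|=\sum_i\delta_i$. Replacing $\beta$ by a conjugate of some $\beta_j$, we may assume that $\beta$ and $\kappa$ have the same base state $\sigma$. The level $j$ lifts of $\kappa$ are directed loops in $Y_j$, and their values of $|\delta|$ add up to $|\delta(\kappa)|$. By minimality, exactly one of them has $\delta\neq0$. By ($*$), $\kappa$ is odd. Hence all $\delta_i(\kappa_j)$ are positive, $\kappa_j$ is minimal too, and $\kappa_j$ visits every $\sigma_x$ with $x\in X^j$.

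Identify states that are joined by arrows labeled by letters, and regard the states over edges as the edges of the resulting graph. In this graph $\kappa_j$ is a \emph{simple} cycle. Otherwise, since letter arrows are reversible, it would split into two directed loops with smaller positive $|\delta|$.

By (M1) and (M2), the number of arcs into which the $\varphi^j$-preimages of the vertices cut any given edge tends to infinity with $j$. The loop $\beta_j$ is a concatenation of sections $\beta_x$, each of which starts at $\sigma_x$ and crosses at most $|\beta|$ of these arcs. So, for large $j$, no passage of $\beta_j$ takes place within a single $\beta_x$. Every state through which $\beta_j$ makes a passage is therefore some $\sigma_x$, and lies on $\kappa_j$. Up to backtracks, $\beta_j$ is thus a closed path in the simple cycle $\kappa_j$. So $\delta(\beta_j)$ is a multiple of $\delta(\kappa_j)$, which proves the lemma for odd loops.

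Now let $\beta$ be arbitrary. The number of its level $j$ lifts with $\delta\neq0$ is nondecreasing by \eqref{eq:sum}, and bounded by \eqref{eq:total}. Once it is constant, all these lifts are odd by ($*$). So the lemma holds for all lifts of $\beta$ at some level. It remains to note that the conclusion passes from the lifts of a loop to the loop itself. If there is one lift, use \eqref{eq:sum}. If there are two, they have the same $\delta_0$ by \eqref{eq:half}, hence the same sign, and \eqref{eq:sum} applies again.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigid}]
The walks $w,w'$ have the same state at time $0$, because their pasts agree, and at time $k$, because their futures agree. Following $w_{[0,k)}$ forwards and $w'_{[0,k)}$ backwards gives a regular loop with $\delta=0$.

By Lemma~\ref{lem:parity}, the value of a regular loop with $\delta=0$ fixes $X$. Its two lifts have $\delta_0=0$ by \eqref{eq:half}, so they have $\delta=0$ by Lemma~\ref{lem:sign}. By induction, the value acts trivially on every level.
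\end{proof}

\section{The entropy vanishes}\label{sec:entropy}

We first show that a small set of sections cannot do much of the walking. Put $e_1=e_c$, and choose edges $e_2,\dots,e_m$ such that $e_i$ covers $e_{i+1}$ for $i<m$. Let $u$ be a finite segment of a walk in $\Omega$. With $C$ from Proposition~\ref{prop:measure}(c), put
\[
b_i(u)=\max\{t_{e_i}(u)-2C,0\},\qquad \Gamma(u)=\bigl(b_1(u)\cdots b_m(u)\bigr)^{1/m}.
\]

\begin{lemma}\label{lem:holder}
If $W\subset X^j$ and $\theta=\#W/2^j$, then $\sum_{x\in W}\Gamma(u_x)\leq\theta^{1/m}\,\Gamma(u)$.
\end{lemma}

\begin{proof}
By \eqref{eq:mono}, $b_i(u_0)+b_i(u_1)\leq b_{i+1}(u)$ for $i<m$. Each traversal of $e^0$ or $e^1$ by $u_\eps$ uses its own traversal of $e_c$ by $u$, so $t_{e^0}(u_\eps)+t_{e^1}(u_\eps)\leq t_{e_c}(u)$. As $e_m$ has class $0$, this gives $b_m(u_\eps)\leq b_1(u)/2$. Let $\theta_\eps$ be the density of $W$ in $\eps X^{j-1}$. By induction on $j$ and H\"older's inequality, the sum is at most
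\[
\sum_{\eps}\Bigl(\frac{\theta_\eps b_1(u)}2\prod_{i<m}b_i(u_\eps)\Bigr)^{1/m}
\leq\Bigl(\theta\, b_1(u)\prod_{i<m}b_{i+1}(u)\Bigr)^{1/m}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
We show that $h(\nu)=0$, contradicting Proposition~\ref{prop:measure}. Fix large integers $L$ and $N$. Implied constants depend only on $S$ and $C$.

By Proposition~\ref{prop:rigid}, the value $[w_{[0,k)}]$ is almost surely a function of the steps outside $[0,k)$ and of the multiplicities of the steps inside. By martingale convergence, there are $R\geq1$ and a set $B$ with $\nu(B)\leq N^{-2}$ such that, for $w\notin B$ and $k\leq N^2$, this value is given by a fixed function of these multiplicities and of the $R$ steps on either side of $[0,k)$.

Put $\rho=RN$ and $n=N2^j$, and let $j\to\infty$. Let $w$ have law $\nu$, and write $w_{[-\rho n,\,n+\rho n)}=A^-UA^+$ with $|A^\pm|=\rho n$. Let $E_l=\Ent w_{[0,l)}$. Since $E_l/l$ converges, the mutual information of $U$ and $(A^-,A^+)$ is at most
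\[
E_n+2E_{\rho n}-E_{(2\rho+1)n}=o(n).
\]
Therefore
\begin{equation}\label{eq:cond}
n\,h(\nu)\leq\Ent[U]\leq\Ent\bigl([U]\bigm|A^-,A^+\bigr)+o(n).
\end{equation}

Call $x\in X^j$ \emph{bad} if $U_x$ is nonempty and one of the following holds.
\begin{enumerate}[label=(\roman*)]
\item $|U_x|>N^2$.
\item The section $w_x$, recentered at the first step of $U_x$, lies in $B$.
\item The section $w_x$ makes fewer than $R$ steps during $A^-$ or during $A^+$.
\end{enumerate}
By Proposition~\ref{prop:measure}(b), each of (i) and (ii) holds for at most $n/N^2=2^j/N$ words $x$ on average. For (iii), divide time into windows of length $n$ and follow one section. Among any $\rho$ consecutive windows, at most $R$ can contain a step while the preceding $\rho$ windows contain fewer than $R$ steps. The same holds for the following $\rho$ windows. The pair $(w,x)$ with $x$ uniform is stationary, so (iii) has probability at most $2R/\rho=2/N$. Hence the proportion $\theta$ of bad words satisfies $\E\theta\leq4/N$.

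Given $A^\pm$, the element $[U]$ is determined by the following data: its action on $X^j$; the set of bad words; the multiplicities of the steps in $U_x$ for $x$ not bad; and the whole walk $U_x$ for $x$ bad. Indeed, the action on $X^j$ tells us which section of $A^+$ continues $U_x$, so $[U_x]$ can be computed whenever $x$ is not bad. The binary tree of depth $j$ has $2^{2^j-1}$ automorphisms. Thus
\begin{equation}\label{eq:code}
\Ent\bigl([U]\bigm|A^-,A^+\bigr)=O\Bigl(2^j\log N+\E\sum_{x\text{ bad}}|U_x|\Bigr).
\end{equation}

Cut each bad $U_x$ into blocks of length $L$ and a shorter remainder. At most $\Gamma(U_x)+2C$ of the blocks traverse all of $e_1,\dots,e_m$. Let $B_L$ be the set of walks in which some block of $L$ consecutive steps containing time $0$ fails to traverse one of these edges. At each step in any other block, the recentered section lies in $B_L$. By Lemma~\ref{lem:holder}, Jensen's inequality, and Proposition~\ref{prop:measure}(b),
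\[
\E\sum_{x\text{ bad}}|U_x|\leq L(4/N)^{1/m}n+L(2C+1)2^j+n\,\nu(B_L).
\]
Together with \eqref{eq:cond} and \eqref{eq:code}, this gives
\[
h(\nu)=O\Bigl(\frac{\log N}N+\frac L{N^{1/m}}+\nu(B_L)\Bigr).
\]
Let $N\to\infty$ and then $L\to\infty$. By Proposition~\ref{prop:measure}(a), $\nu(B_L)\to0$. So $h(\nu)=0$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Contact points and renormalization}\label{sec:renorm}

Corollary~\ref{cor:conj} follows from Theorem~\ref{thm:main} and the next lemma, whose proof is the usual thickening argument.

\begin{lemma}
Let $f$ be a postcritically-finite quadratic polynomial whose Julia set $\JC$ is a dendrite. If its Hubbard tree has a contact point, then $f$ is renormalizable.
\end{lemma}

\begin{proof}
Take $a,n,K,K'$ as in Definition~\ref{def:contact}. The point $a$ is repelling, and $\JC\setminus\{a\}$ has finitely many components. Passing to a multiple of $n$, we may assume that $f^n$ preserves the germ at $a$ of each of them. By (K2) we may also assume that $K$ contains a critical point of $f^n$. Let $A$ be the union of $\{a\}$ and the components that meet $K$. It is closed and does not contain $K'$. Let $\KC\neq\JC$ be the component containing $K$ of the set $\bigcap_{k\geq0}f^{-kn}(A)$.

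The component of $f^{-n}(\KC)$ containing $\KC$ lies in $A$. Otherwise it would contain an arc leaving $A$ at $a$, and the image of this arc would leave $A$ as well. So this component equals $\KC$.

Let $N_r$ be the $r$-neighborhood of $\KC$ in the orbifold metric. There is $\lambda>1$ such that, for small $r$, the component of $f^{-n}(N_r)$ containing $\KC$ lies in $N_{r/\lambda}$. Choose a smoothly bounded domain between $N_{r/\sqrt\lambda}$ and $N_r$, and fill its holes to obtain a Jordan domain $V$. Since $\KC$ does not separate the plane, $\overline V$ contains no critical value of $f^n$ outside $\KC$ when $r$ is small. Let $U$ be the component of $f^{-n}(V)$ containing $\KC$. It is a Jordan domain that lies in the filling of $N_{r/\lambda}$, so $\overline U\subset V$. Also $U\cap f^{-n}(\KC)=\KC$ for small $r$.

Thus all critical points of $f^n\colon U\to V$ lie in $\KC$, and its filled Julia set is connected. Its degree is at least $2$ by the choice of $n$. The degree is less than $2^n$, since otherwise $f^{-n}(\KC)=\KC$, which would force $\KC=\JC$.
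\end{proof}

\section{Non-renormalizable polynomials of degree $d\geq3$}\label{sec:degrees}

We now prove Theorem~\ref{thm:degrees}. For $d=2$ no such polynomial exists, by Corollary~\ref{cor:conj} and the linear growth of $\img(z^2-2)$. Let $d\geq3$.

\subsection{Construction of the polynomial}
Put $\theta=1/(d^2(d+1))$ and
\[
\Theta_1=\{\theta-\tfrac1d,\ \theta\},\qquad\Theta_2=\{\tfrac1d,\dots,\tfrac{d-1}d\}.
\]
Under multiplication by $d$ modulo $1$ we have
\[
\Theta_1\mapsto\tfrac1{d(d+1)}\mapsto\tfrac1{d+1}\leftrightarrow-\tfrac1{d+1},\qquad\Theta_2\mapsto0\mapsto0 .
\]
So $\Theta_1,\Theta_2$ are unlinked, each maps to a single angle, all their angles are strictly preperiodic, and $\sum_i(\#\Theta_i-1)=d-1$. By the realization theorem for such critical portraits \cite{BFH,Po}, there is a monic polynomial $f$ of degree $d$ for which the external rays in $\Theta_i$ land at a common point $o_i$, for $i=1,2$.

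Let $z_1,z_2,z_3,z_0$ be the landing points of the rays at angles $\frac1{d(d+1)}$, $\frac1{d+1}$, $-\frac1{d+1}$, $0$. Rays of different periods do not land together, so $o_1\neq o_2$. Hence $o_1,o_2$ are the only critical points, with local degrees $2$ and $d-1$. They are strictly preperiodic, so the Julia set $\JC$ is a dendrite.

The rays in $\Theta_1\cup\Theta_2$ cut the plane into $d$ sectors, given by the angles
\[
I_0=(\theta-\tfrac1d,\theta),\quad I_1=(-\tfrac1d,\theta-\tfrac1d)\cup(\theta,\tfrac1d),\quad I_k=(\tfrac{k-1}d,\tfrac kd)\ \ (2\leq k<d).
\]
The points $z_1,z_2$ lie in sector $1$, and $z_3,z_0$ in sector $0$. The four points are distinct and not critical.

Rays that land at the same $z_i$ have the same itinerary. The only angle whose orbit stays in $I_0$ is $0$. Consider a periodic angle whose orbit alternates between $I_0$ and $I_1$. The orbit avoids $(0,\theta)$, which is mapped in two steps into $(0,\frac1{d+1})$, and through $I_1$ only into $(\frac1{d(d+1)},\frac1{d+1})$, an interval disjoint from $I_0$. It then also avoids $(-\frac1d,\theta-\frac1d)$, whose image meets $I_0$ in $(0,\theta)$. So the base $d$ digits of the angle alternate between $0$ and $d-1$, and the angle is $\pm\frac1{d+1}$. Thus exactly one ray lands at each of $z_0,z_2,z_3$, and hence at $z_1$. All finite postcritical points are therefore leaves of $\JC$.

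\subsection{Exponential growth}
Cut the plane along the four rays that land at the $z_i$. The complement $D$ is simply connected, and $f^{-1}(D)\subset D$ has one component in each sector. Let $g_i$ be a loop that crosses only the ray at $z_i$, and does so once. With connecting paths in $D$, the generators act on $\{0,\dots,d-1\}^*$ as follows. The element $g_1$ interchanges the first letters $0$ and $1$. The element $g_0$ permutes the first letters $1,\dots,d-1$ cyclically. The elements $g_2,g_3$ fix the first letter. The nontrivial first-level sections are
\[
g_2|_1=g_1,\qquad g_2|_0=g_3,\qquad g_3|_1=g_2,\qquad g_0|_0=g_0 .
\]

On binary words, $g_1,g_2,g_3$ act as the generators for $z^2+i$. So $t=g_1g_2g_3$ is transitive on $\{0,1\}^k$ by Lemma~\ref{lem:product}. In an arbitrary word, $t$ changes nothing from the first non-binary letter on, and $g_0$ changes only the first nonzero letter.

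For a word $u$ of length $k$, define a binary word $\pi(u)$ as follows. If $u$ is binary, let $\pi(u)=u$. Otherwise write $u=u'iy$ with $i\geq2$ and $y$ binary, and let $\pi(u)=0^{|u'|}1y$. Then
\[
\pi(u^{g_0})=\pi(u),\qquad \pi(u^t)\in\{\pi(u),\pi(u)^t\}.
\]
Apply to $0^k$ a positive word in $t$ and $g_0t$ of length less than $2^k$. After the first $t$, the value of $\pi$ is always $(0^k)^{t^s}$ with $1\leq s<2^k$. So the orbit never returns to $0^k$. In particular, nonempty positive words are nontrivial. Now apply the same word to $0^k1$. By what we just proved, $g_0$ can change the last letter only at the very first step. So the last letter of the result is non-binary exactly when the word begins with $g_0t$. Hence $t$ and $g_0t$ generate a free semigroup.

\subsection{The polynomial is not renormalizable}
Let $\JC_k$ be the part of $\JC$ in the closure of sector $k$. It is mapped homeomorphically onto $\JC$. Let $Q$ be the tripod spanned by $z_1,z_2,z_3$. Then $Q\cap\JC_1$ is the tripod spanned by $z_1,z_2,o_1$, and $f$ maps it onto $Q$. The remaining arc $[o_1,z_3]$ is mapped onto $[z_1,z_2]$. So the center $\alpha$ of $Q$ is fixed, and the legs are mapped as follows:
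\[
[\alpha,z_1]\to[\alpha,z_2]\to[\alpha,z_3]\to[\alpha,z_1]\cup[\alpha,z_2].
\]
By expansion, every arc in $Q$ is mapped onto $Q$ by all large iterates.

Let $g\colon\JC\to\JC_0$ be the inverse branch of $f$. It maps $[z_0,z_1]$ onto its subarc $[z_0,o_1]$. By expansion, the arcs $g^l([z_0,z_1])$ shrink to $z_0$. So all large iterates of any initial segment of $[z_0,z_1]$ contain $Q$.

Suppose that $f^n\colon U\to V$ is a renormalization with filled Julia set $\KC\subset\JC$. Then $\KC$ is a nondegenerate continuum, and it is a component of $f^{-kn}(\KC)$ for all $k\geq1$. It contains a critical point of $f^n$, hence one of the periodic leaves $z_0,z_2,z_3$. So it contains an initial segment of every arc of $\JC$ starting at that leaf, and therefore $Q\subset\KC$.

The arcs $g^l([z_1,o_1])$, $l\geq0$, form a connected chain that starts in $Q$, and each of them is eventually mapped into $Q$. So they lie in $\KC$, and so does their limit $z_0$. Thus $\KC$ contains all critical values of $f^n$, and $f^{-n}(\KC)$ is connected. It follows that $f^{-n}(\KC)=\KC\subset U$, so $f^n\colon U\to V$ has degree $d^n$. This contradiction completes the proof of Theorem~\ref{thm:degrees}.

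\end{document}
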